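\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\diag}{\mathrm{diag}}

\title[The least charge of a regular instanton]{The least charge of a regular instanton on a closed $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Taubes' existence theorem produces $\SU(2)$-instantons on a closed, oriented $4$-manifold once the charge exceeds about $\frac43 b^+$. We lower this to $b^++1$ for every Riemannian metric (to $b^++2$ when $b^+\equiv 2 \bmod 4$). The instantons we obtain are irreducible and regular, and for such instantons the bound is optimal whenever $b^+\equiv 3\bmod 4$. For an open dense set of metrics, charge $\frac47 b^++4$ suffices.
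\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Taubes \cite{T82,T84} proved that a closed, oriented Riemannian $4$-manifold carries irreducible anti-self-dual (ASD) connections on every $\SU(2)$-bundle of sufficiently large second Chern number $k$. The explicit range in \cite{T84} is $k\geq \frac43 b^+$, with exceptions for small $b^+$. In the other direction, the index formula \cite{AHS} shows that an irreducible connection at which the moduli space is cut out transversely must satisfy $8k\geq 3(1-b_1+b^+)$. To our knowledge, Taubes' range has not been improved for general $4$-manifolds, and the optimal range has remained unknown. Theorem \ref{thm:A} below finds the optimal slope for transversely cut out solutions, and the exact threshold for infinitely many values of $b^+$.

To state it, let $X$ be a closed, connected, oriented $4$-manifold with a smooth metric $g$, and put $b=b^+(X)$. An \emph{instanton of charge $k$} is an ASD connection $A$ on the $\SU(2)$-bundle with $c_2=k$. It is \emph{regular} if $d_A^+$ is surjective. Set
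\[
\kappa(b)=\begin{cases}\max(b,1) & \text{if } b\equiv 0 \bmod 4,\\ b+1 & \text{if $b$ is odd},\\ b+2 & \text{if } b\equiv 2\bmod 4.\end{cases}
\]

\begin{mainthm}\label{thm:A}\mbox{}
\begin{itemize}
\item[(a)] For every $(X,g)$ and every integer $k\geq\kappa(b)$, there is an irreducible, regular instanton of charge $k$ on $X$.
\item[(b)] For every $b\equiv 3\bmod 4$, there is a simply-connected $(X,g)$ with $b^+(X)=b$ that has no regular instanton of charge less than $\kappa(b)=b+1$.
\end{itemize}
\end{mainthm}

Part (a) is proved in Section \ref{sec:all}, and part (b) in Section \ref{sec:opt}. As an example, a compact K\"ahler surface has $b^+=2p_g+1$. So for every K\"ahler class and every $k\geq 2p_g+2$, it carries a stable rank two bundle $E$ with trivial determinant, $c_2(E)=k$ and $H^2(\mathrm{End}_0E)=0$.

Our approach resembles in outline that of Duncan and Hambleton \cite{DH}, who reach the range $k\geq b^++1$ on certain $4$-manifolds with cylindrical ends and $b^+\leq 1$. They solve a modified ASD equation, gain surjectivity by freeing a finite-dimensional datum, and then choose the parameters at several gluing sites so that the modification vanishes. For them the freed datum is the limit at infinity. On a closed manifold there is no such limit, and we free instead the \emph{relative positions} of four instantons that have collided at one point. The collision is a degenerate configuration at which the leading obstruction vanishes identically. Moving the four centers apart detects first derivatives of the harmonic forms, and this is the source of the improvement.

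\begin{remark}
(a) For algebraic surfaces, Gieseker \cite{Gi} constructed stable bundles with $c_1=0$ and $c_2\geq 4(\lfloor p_g/2\rfloor+1)$. The number $2p_g+2$ also appears in Friedman's work on elliptic surfaces \cite{Fr}. These arguments depend on the complex structure. Instantons of small charge on general $4$-manifolds are of interest in the approach of Feehan and Leness \cite{FL} to the Bogomolov--Miyaoka--Yau inequality.

\medskip

(b) The examples in Theorem \ref{thm:A}(b) are spin elliptic surfaces. The argument for them is a short application of Riemann--Roch, and we make no claim of novelty for it. The new point is that its bound is attained on every Riemannian $4$-manifold with the same $b^+$.
\end{remark}

To state the gluing result we use, let $V$ be the space of harmonic self-dual $2$-forms on $X$. A \emph{gluing datum} is a pair $(x,M)$, where $x\in X$ and $M\colon\su(2)\to\Lambda^+_x$ is a positive multiple of an oriented isometry. A list $p=(x_i,M_i)_{i=1}^k$ of gluing data determines a linear functional on $V\otimes\su(2)$:
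\begin{equation}\label{eq:Phi}
\Phi(p)(\xi)=\sum_{i=1}^k\langle \xi(x_i),M_i\rangle .
\end{equation}
We call $p$ a \emph{regular zero} if $\Phi(p)=0$ and $D\Phi$ is surjective at $p$. Both the $x_i$ and the $M_i$ are variables here.

\begin{mainthm}\label{thm:B}
If $\Phi$ has a regular zero consisting of $k\geq1$ gluing data at distinct points, then $X$ admits an irreducible, regular instanton of charge $k$.
\end{mainthm}

The map $\Phi$ and the existence assertion go back to Taubes \cite{T84} and Donaldson \cite{Do}. We give a complete proof because we need regularity, and because for us the surjectivity of $D\Phi$ relies on the positions $x_i$.

For generic metrics every irreducible instanton is regular \cite{FU}, and the threshold turns out to be much lower than in Theorem \ref{thm:A}(b).

\begin{mainthm}\label{thm:C}
For an open dense set of smooth metrics on $X$, there is an irreducible, regular instanton of every charge $k\geq 4\lfloor b/7\rfloor+4$.
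\end{mainthm}

The three slopes have a simple origin. Four instantons at one point can cancel the three components of the value of a harmonic form, which gives $4/3$. Using the relative positions, they cancel at least four functionals on $V$ for any metric, and seven for a generic metric. Theorem \ref{thm:C} does not reach the slope $3/8$ permitted by the index formula; Section \ref{sec:issues} lists what remains open.

\tableofcontents

\section{Background on the obstruction map}\label{sec:background}

\subsection{Harmonic forms}

The elements of $V$ are the closed self-dual forms. We repeatedly use unique continuation: a closed self-dual or anti-self-dual form on a connected manifold that vanishes on a non-empty open set is zero.

We identify $\su(2)$ with $\R^3$, with standard basis $e_1,e_2,e_3$, and so identify $V\otimes\su(2)$ with $V^3$. For $\xi=(\omega_1,\omega_2,\omega_3)\in V^3$, we regard $\xi(x)$ as the linear map $\R^3\to\Lambda^+_x$ with columns $\omega_a(x)$.

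\subsection{The standard instanton}

On Euclidean $\R^4$, with coordinate $z$, define
\[
\alpha_{y,M}=d^*\big(|z-y|^{-2}M\big)\qquad\text{for } y\in\R^4,\ M\in\Lambda^+\otimes\su(2).
\]
On self-dual forms $d^+d^*=\frac12\Delta$, so $d^+\alpha_{y,M}=2\pi^2M\delta_y$. Hence, if $\xi'$ is a closed self-dual $\su(2)$-valued form on a closed ball $B$ with $y$ in its interior, then
\begin{equation}\label{eq:residue}
\int_{\partial B}\langle\alpha_{y,M}\wedge\xi'\rangle=2\pi^2\langle M,\xi'(y)\rangle .
\end{equation}
We normalize the orientation and the invariant inner product of $\su(2)$ so that, when $M$ is $\tau>0$ times an oriented isometry,
\[
a_M=\frac{|z|^2}{\tau+|z|^2}\,\alpha_{0,M}
\]
is the charge one instanton of scale $\sqrt\tau$ in its singular gauge; see \cite{DK,FU}. Its curvature is bounded by $C\tau(\tau+|z|^2)^{-2}$, and the components of its curvature at the origin span $\su(2)$.

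\subsection{Regular zeros}

The gluing data form a fiber bundle $\cC\to X$ with $4$-dimensional fibers $\cC_x$. The tangent space of $\cC_x$ at $M$ consists of the maps $M(c+S)$ with $c\in\R$ and $S$ skew. Thus $\xi\in V^3$ annihilates the image under $D\Phi$ of the variations of one datum $(x,M)$ within its fiber exactly when
\begin{equation}\label{eq:vert}
M^T\xi(x)\ \text{ is symmetric and trace-free}.
\end{equation}
It annihilates the image of the parallel displacement of $(x,M)$ in the direction $v\in T_xX$ exactly when
\begin{equation}\label{eq:hor}
\langle\nabla_v\xi(x),M\rangle=0 .
\end{equation}

The map $\Phi$ is defined whether or not the $x_i$ are distinct. The next lemma lets us work with coincident points.

\begin{lemma}\label{lem:perturb}\mbox{}
\begin{itemize}
\item[(a)] Let $N'\subseteq\cC^{k'}$ and $N''\subseteq\cC^{k''}$ be submanifolds, and let $p_0'\in N'$ be a zero of $\Phi$. Let $\Xi\subseteq V^3$ be the annihilator of $D\Phi(T_{p_0'}N')$. Suppose that the map $p''\mapsto\Phi(p'')|_\Xi$ on $N''$ has a regular zero $p_0''$. Then for small $\tau>0$, the map $\Phi(p')+\tau\Phi(p'')$ on $N'\times N''$ has a regular zero, which tends to $(p_0',p_0'')$ as $\tau\to0$.
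\item[(b)] Let $p\in\cC^k$ be a regular zero. Suppose that whenever $x_i=x_j$ with $i\neq j$, there is a coordinate function $c$ near this point such that $D\Phi$ is still surjective on the variations that fix $c(x_i)$ and $c(x_j)$. Then for every $k'\geq k$, there is a regular zero consisting of $k'$ gluing data at distinct points.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In a chart on $N'$, the maps
\[
(u,p'')\longmapsto\tau^{-1}\Phi(p_0'+\tau u)+\Phi(p'')
\]
converge in $C^1_{loc}$ to $D\Phi(u)+\Phi(p'')$. By hypothesis, the limit has a regular zero of the form $(u_0,p_0'')$. Regular zeros persist under $C^1$-small perturbations.

(b) Near $p$ the zero set $Z$ is a manifold of regular zeros. The hypothesis says that $(c(x_i),c(x_j))\colon Z\to\R^2$ is a submersion at $p$. So each set $\{x_i=x_j\}$ is nowhere dense in $Z$ near $p$, which settles $k'=k$. To add a datum at a new point, apply (a) with $\Xi=0$, noting that $\tau\Phi(x,M)=\Phi(x,\tau M)$.
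\end{proof}

\section{Gluing at a regular zero}\label{sec:gluing}

In this section we prove Theorem \ref{thm:B}. Let $p_0$ be a regular zero at distinct points.

\subsection{Set-up for gluing}

Fix a small compact neighborhood $\cN$ of $p_0$, a small $r_0>0$, and a smooth function $\psi\geq0$ on $X$ that is not identically zero. Choose these so that, for all $p\in\cN$, the balls $B_{2r_0}(x_i)$ are disjoint normal coordinate balls that miss the support of $\psi$. By unique continuation, $\int_X\psi\langle\cdot,\cdot\rangle$ is an inner product on $V^3$.

Let $\chi$ be a cutoff function equal to $1$ on $[0,r_0]$ and supported in $[0,2r_0)$. Using normal coordinates $z_i$ at $x_i$, define a connection on the trivial bundle over $X\setminus\{x_i\}$ by
\[
A'=A'(\eps,p)=\sum_i\chi(|z_i|)\,a_{\eps^2M_i}.
\]
It extends to a smooth connection on the bundle with $c_2=k$. Let $r$ be the distance to $\{x_i\}$, and put $w=(\eps^2+r^2)^{1/2}$. The metric is Euclidean up to $O(|z_i|^2)$, so
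\begin{equation}\label{eq:error}
|\nabla^jF_{A'}|\leq C_j\eps^2w^{-4-j},\qquad |\nabla^jF^+_{A'}|\leq C_j\eps^2w^{-2-j}.
\end{equation}
Here $\nabla=\nabla_{A'}$, and all constants are independent of $p\in\cN$ and of small $\eps$.

We use the weighted H\"older norms
\[
\|u\|_{m,\delta}=\sup_{x\in X}\Big(\sum_{j\leq m}w^{\delta+j}|\nabla^ju|+w^{\delta+m+\frac12}[\nabla^mu]_{\frac12,\,B_{cw}(x)}\Big),
\]
where $c>0$ is small and fixed. After $B_{cw}(x)$ is rescaled to unit size, the metric and, in a suitable gauge, the connection have bounded derivatives of all orders. So the Schauder estimates hold uniformly in these norms.

\subsection{The modified equation}

We first solve the ASD equation up to a finite-dimensional term.

\begin{proposition}\label{prop:modified}
For small $\eps$ and all $p\in\cN$, there are a smooth connection $A=A'+a$ and an element $h=h_\eps(p)\in V^3$ with
\begin{equation}\label{eq:modified}
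F_A^+=\psi h,\qquad \|a\|_{1,3/2}+|h|\leq C\eps^2 .
\end{equation}
The map $h_\eps$ is continuous. For each $\xi\in V^3$, uniformly in $p\in\cN$,
\begin{equation}\label{eq:leading}
\lim_{\eps\to0}\ \eps^{-2}\int_X\psi\langle h_\eps(p),\xi\rangle=-2\pi^2\,\Phi(p)(\xi).
\end{equation}
\end{proposition}

\begin{proof}
We seek $a$ in the form $d_{A'}^*u$, where $u$ is a self-dual form that is $L^2$-orthogonal to $\psi V^3$. On such pairs $(u,h)$, define
\[
L(u,h)=d_{A'}^+d_{A'}^*u-\psi h .
\]

\medskip
\noindent\emph{Claim: For small $\eps$, the operator $L$ is invertible, and}
\[
\|u\|_{2,1/2}+|h|\leq C\|L(u,h)\|_{0,5/2}.
\]

We postpone the proof of the claim. The equation to be solved is
\[
L(u,h)=-F_{A'}^+-(d_{A'}^*u\wedge d_{A'}^*u)^+ .
\]
By \eqref{eq:error}, we have $\|F^+_{A'}\|_{0,5/2}\leq C\eps^2$. Since $w\geq\eps$, we also have
\[
\|(d_{A'}^*u\wedge d_{A'}^*u')^+\|_{0,5/2}\leq C\eps^{-1/2}\|u\|_{2,1/2}\|u'\|_{2,1/2}.
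\]
The contraction mapping principle gives a unique solution in a ball of radius $C\eps^2$, and it is smooth by elliptic regularity. For fixed $\eps$, the bundles for nearby $p$ can be identified by maps that depend smoothly on $p$. The equation then varies continuously, and so does $h_\eps$.

To prove \eqref{eq:leading}, take any sequences $\eps\to0$ and $p\to p_*=(x_i,M_i)$. Away from the $x_i$, regard $A$ as a $1$-form. By the estimate in \eqref{eq:modified}, after passing to a subsequence, $\eps^{-2}h\to h_*$ and
\begin{equation}\label{eq:limit}
\eps^{-2}A\longrightarrow\alpha\quad\text{in } C^1_{loc}(X\setminus\{x_i\}),\qquad \eps^{-2}F_A\longrightarrow d\alpha .
\end{equation}
The limit satisfies $d^+\alpha=\psi h_*$, and near $x_i$ it satisfies
\begin{equation}\label{eq:pole}
|\alpha-\alpha_{0,M_i}|\leq Cr^{-3/2},\qquad |d\alpha-d\alpha_{0,M_i}|\leq Cr^{-5/2}.
\end{equation}
Stokes' theorem, \eqref{eq:pole} and \eqref{eq:residue} now give
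\[
\int_X\psi\langle h_*,\xi\rangle=-\sum_i\lim_{r\to0}\int_{\partial B_r(x_i)}\langle\alpha\wedge\xi\rangle=-2\pi^2\,\Phi(p_*)(\xi).
\]
The sequences were arbitrary, so \eqref{eq:leading} follows.

\medskip

It remains to prove the claim. The operator $L$ has index zero, so the estimate suffices. If it fails, there are sequences with $\eps\to0$, $p\to p_*$ and $\|u\|_{2,1/2}+|h|=1$, such that $f=L(u,h)$ has $\|f\|_{0,5/2}\to0$.

The Weitzenb\"ock formula for $d^+_{A'}d^*_{A'}$ involves only the curvature of $g$ and $F^+_{A'}$, both of which are bounded. By Kato's inequality, it follows that
\[
(\Delta+1)|u|\leq C(|u|+|f|+|h|)
\]
in the weak sense. The Green's function of $\Delta+1$ is positive and at most $C\,\mathrm{dist}^{-2}$. Integration against it takes $w^{-5/2}$ to $O(w^{-1/2})$, and takes $w^{-1/2}$ to $O(1)$. Hence
\begin{equation}\label{eq:kato}
|u|\leq C\|f\|_{0,5/2}\,w^{-1/2}+C .
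\end{equation}
A subsequence therefore converges in $C^2_{loc}(X\setminus\{x_i\})$ to a bounded $u_*$, with $h\to h_*$ and $d^+d^*u_*=\psi h_*$. As $u_*$ is bounded, this equation holds across the $x_i$. Pairing it with $h_*$ shows that $h_*=0$. So $u_*$ lies in $V^3$ and is orthogonal to $\psi V^3$, whence $u_*=0$.

Together with \eqref{eq:kato}, this shows that $\sup w^{1/2}|u|\to0$. The Schauder estimates then give $\|u\|_{2,1/2}+|h|\to0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Choose a closed disk of dimension $3b$ in $\cN$, centered at $p_0$, on which $\Phi$ is a diffeomorphism onto its image. By \eqref{eq:leading} and the Brouwer degree, $h_\eps$ has a zero $p_\eps$ in this disk for all small $\eps$, and $p_\eps\to p_0$. (If $b=0$, take $p_\eps=p_0$.) The corresponding connection $A_\eps$ is an instanton of charge $k$. By \eqref{eq:error} and \eqref{eq:modified},
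\begin{equation}\label{eq:curv}
|F_{A_\eps}|\leq C\eps^2w^{-4},\qquad |F_{A_\eps}-F_{A'}|\leq C\eps^2w^{-5/2}.
\end{equation}
At $x_1$ the form $F_{A'}$ has size $\eps^{-2}$. So the components of $F_{A_\eps}(x_1)$ span $\su(2)$ for small $\eps$, and $A_\eps$ is irreducible.

Suppose that $A_\eps$ fails to be regular along a sequence $\eps\to0$. Then there are self-dual forms $\xi_\eps$ with $d_{A_\eps}\xi_\eps=0$ and $\sup|\xi_\eps|=1$. As above, $(\Delta+1)|\xi_\eps|\leq C|\xi_\eps|$, so
\[
1\leq Cs^2+Cs^{-2}\|\xi_\eps\|_{L^1}\qquad\text{for all } s>0 .
\]
Thus $\|\xi_\eps\|_{L^1}$ is bounded below. A subsequence converges away from the points $x_i$ of $p_0$ to a bounded, non-zero, closed self-dual form, which extends to an element $\xi\in V^3$. We may also assume that \eqref{eq:limit} holds. We will show that $\xi$ annihilates the image of $D\Phi$ at $p_0$, contradicting the regularity of $p_0$.

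The tool is a conservation law; balancing identities of a similar kind appear in Yin's work on Yang--Mills bubbling \cite{Yin}. Fix $i$. In the normal coordinates $z_i$, let $Y$ be an infinitesimal Euclidean translation, rotation or dilation. The trace-free part of $\mathcal{L}_Yg$ is $O(|z_i|)$.

Write $F=F_{A_\eps}$. The form $d_{A_\eps}\iota_YF$ is the derivative of the pullback of $F$ under the horizontal lift of the flow of $Y$. This pullback is anti-self-dual for the pulled-back metric, and so
\[
|(d_{A_\eps}\iota_YF)^+|\leq C|z_i|\,|F| .
\]
Since $\xi_\eps$ is closed and self-dual, Stokes' theorem and \eqref{eq:curv} give, for $r<r_0$,
\[
\Big|\int_{\partial B_r}\langle\iota_YF\wedge\xi_\eps\rangle\Big|\leq C\int_{B_r}|z_i|\,\eps^2w^{-4}\leq C\eps^2r .
\]
Dividing by $\eps^2$ and letting $\eps\to0$, we obtain
\[
\Big|\int_{\partial B_r}\langle\iota_Yd\alpha\wedge\xi\rangle\Big|\leq Cr .
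\]

Let $\xi'$ be the first order Taylor polynomial of $\xi$ at $x_i$. It is closed, and self-dual for the Euclidean metric. By \eqref{eq:pole}, replacing $\alpha$ by $\alpha_{0,M_i}$ and $\xi$ by $\xi'$ changes the last integral by $O(r^{1/2})$. As $\xi'$ is closed, Cartan's formula then gives
\[
\lim_{r\to0}\int_{\partial B_r}\langle\mathcal{L}_Y\alpha_{0,M_i}\wedge\xi'\rangle=0 .
\]
The flow of $Y$ pulls $\alpha_{0,M_i}$ back to a family $\alpha_{y(t),M(t)}$. By \eqref{eq:residue}, the integral is independent of $r$ and equals
\[
2\pi^2\,\frac{d}{dt}\Big|_{t=0}\langle M(t),\xi'(y(t))\rangle .
\]
Translations move $y$ in all directions. Rotations and dilations move $M$ in all directions in $\cC_{x_i}$, because $\mathrm{SO}(4)\to\mathrm{SO}(\Lambda^+)$ is onto. So $\xi$ satisfies \eqref{eq:vert} and \eqref{eq:hor} at every datum of $p_0$, as required. \qed

\section{Clusters of gluing data}\label{sec:clusters}

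The rest of the existence proofs takes place in the space $V$.

\subsection{Clusters of four}

Let $D_0,\dots,D_3$ be the four diagonal matrices in $\mathrm{SO}(3)$. Given $y\in X$ and an oriented orthonormal frame $F=(f_1,f_2,f_3)$ of $\Lambda^+_y$, we call the list $(y,FD_m)_{m=0}^3$ a \emph{cluster}. Since $\sum D_m=0$, any union of clusters is a zero of $\Phi$, whatever the metric.

Fix distinct points $y_1,\dots,y_n$ and subspaces $P_j\subseteq T_{y_j}X$. For $\mathbf{f}=(f^1,\dots,f^n)$ with $f^j\in\Lambda^+_{y_j}$, put
\[
K(\mathbf f)=\big\{\omega\in V\ \big|\ \omega(y_j)=0\text{ and }\langle\nabla_v\omega(y_j),f^j\rangle=0\text{ for all $j$ and all } v\in P_j\big\}.
\]

\begin{lemma}\label{lem:cluster}
Place a cluster with frame $(f^j_1,f^j_2,f^j_3)$ at each $y_j$. Consider the variations in which each of the four points over $y_j$ moves independently in a direction in $P_j$, and the $M$'s vary freely. The annihilator of their image under $D\Phi$ is
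\[
K(\mathbf f_1)\times K(\mathbf f_2)\times K(\mathbf f_3),\qquad\text{where } \mathbf f_a=(f^1_a,\dots,f^n_a).
\]
If $\dim K(\mathbf f)\leq e$ for one choice of $\mathbf f$, then for an open dense set of frames all three factors have dimension at most $e$.
\end{lemma}

\begin{proof}
Consider one cluster, and set $N=F^T\xi(y)$. Condition \eqref{eq:vert} says that each $D_mN$ is symmetric and trace-free. The $D_m$ span the diagonal matrices, so the trace conditions force the diagonal of $N$ to vanish. For $a\neq a'$, symmetry gives $N_{aa'}=N_{a'a}$ from one $D_m$, and $N_{aa'}=-N_{a'a}$ from another. So \eqref{eq:vert} is equivalent to $\xi(y)=0$.

Similarly, \eqref{eq:hor} holds for all four data exactly when the diagonal of $F^T\nabla_v\xi(y)$ vanishes. That is, $\langle\nabla_v\omega_a(y),f_a\rangle=0$ for each $a$. This proves the first assertion.

The condition $\dim K(\mathbf f)\leq e$ is Zariski open in $\mathbf f$, and is unchanged by rescaling each $f^j$. If it holds once, it therefore holds on an open dense subset of the product of the unit spheres. The three maps that send the frames to $\mathbf f_1,\mathbf f_2,\mathbf f_3$ are submersions, which gives the second assertion.
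\end{proof}

\subsection{First jets of harmonic forms}

The values of the forms in $V$ may span only a $2$-plane at each point, as they do for the real parts of holomorphic $2$-forms. The next lemma shows that first derivatives always make up for this.

\begin{lemma}\label{lem:jets}
Let $W\subseteq V$ be a subspace and $U\subseteq X$ a non-empty open set. There are $y\in U$, $f\in\Lambda^+_y$ and a hyperplane $P\subset T_yX$ such that the linear map
\begin{equation}\label{eq:jetmap}
W\longrightarrow\Lambda^+_y\oplus P^*,\qquad \omega\longmapsto\big(\omega(y),\ \langle\nabla\omega(y),f\rangle|_P\big)
\end{equation}
has rank at least $\min(4,\dim W)$.
\end{lemma}

\begin{proof}
We first note that if $\omega\in V$ and $\nabla\omega(x)\neq0$, then $\nabla\omega(x)\colon T_xX\to\Lambda^+_x$ has rank at least $2$. Otherwise $\nabla\omega(x)=\ell\otimes f$ with $\ell$ and $f$ non-zero. Then $d\omega(x)=\ell\wedge f\neq0$, since a non-zero self-dual form is non-degenerate.

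Define
\[
W_x=\{\omega\in W\mid\omega(x)=0\},\qquad W_x'=\{\omega\in W_x\mid\nabla\omega(x)=0\}.
\]
After shrinking $U$ to a connected open subset, we may assume that $q=\dim W/W_x$ and $s=\dim W_x/W_x'$ are constant. Then $W_x$ and $W_x'$ form smooth subbundles of $U\times W$. If either subbundle is closed under differentiation of its sections, then it is a constant subspace of $W$. Its elements then vanish on $U$, so it is zero.

For a section $x\mapsto\omega^x$ of $W_x$, differentiating $\omega^x(x)=0$ gives
\begin{equation}\label{eq:diff}
(\partial_v\omega^x)(x)=-(\nabla_v\omega^x)(x).
\end{equation}
Here $\partial_v$ differentiates the map $U\to W$, while $\nabla_v$ differentiates the fixed form $\omega^x$.

If $s=0$, then \eqref{eq:diff} shows that $W_x$ is closed under differentiation. So $W_x=0$, and \eqref{eq:jetmap} is injective. Assume now that $s\geq1$. By \eqref{eq:diff}, for $\omega\in W_x$ the image of $\nabla\omega(x)$ lies in the $q$-dimensional space of values of $W$ at $x$. Hence $q\geq2$, and there are three cases.

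\medskip
\noindent\emph{Case 1: $q=3$.} Take any $y\in U$ and $\omega\in W_y\setminus W'_y$. Choose $f$ and $P$ with $\langle\nabla\omega(y),f\rangle|_P\neq0$. The rank of \eqref{eq:jetmap} is then at least $4$.

\medskip
\noindent\emph{Case 2: $q=2$ and $s\geq2$.} Take any $y\in U$, and a $2$-dimensional space $\mathcal B$ of maps $B=\nabla\omega(y)$ with $\omega\in W_y$. For each non-zero $B\in\mathcal B$, the kernel of $B^T$ has dimension at most $1$. The union of these kernels over the projective line of $\mathcal B$ has measure zero in $\Lambda^+_y$. For $f$ outside this union, the covectors $B^Tf$ form a $2$-dimensional space. Choose $P$ so that this space restricts injectively to $P$. The rank is again at least $4$.

\medskip
\noindent\emph{Case 3: $q=2$ and $s=1$.} The choice made in Case 1 gives rank at least $3$, so it suffices to show that $\dim W=3$, that is, $W'_x=0$. Let $\omega^x$ be a section of $W'_x$. By \eqref{eq:diff}, we have $\partial_u\omega^x\in W_x$. Since $s=1$, it follows that
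\[
\nabla_v(\partial_u\omega^x)(x)=c(u)B(v)
\]
for a covector $c$ and a linear map $B$ of rank at least $2$. Differentiating $(\nabla\omega^x)(x)=0$ shows that the left side equals $-(\nabla^2_{u,v}\omega^x)(x)$. This is symmetric in $u$ and $v$, because $\omega^x(x)=0$. So $c(u)B(v)=c(v)B(u)$, and the rank of $B$ forces $c=0$. Thus $W'_x$ is closed under differentiation, and hence zero.
\end{proof}

\subsection{Clusters of two}

When only one form remains to be cancelled, two gluing data are enough.

\begin{lemma}\label{lem:pair}
Let $\omega_1,\omega_2,\omega_3\in V$ be non-zero at $y$, and put $\Xi=\R\omega_1\times\R\omega_2\times\R\omega_3$. Then the map $p\mapsto\Phi(p)|_\Xi$ on $\cC_y\times\cC_y$ has a regular zero.
\end{lemma}

\begin{proof}
Write $w_a=\omega_a(y)$, and choose a unit vector $u\in\Lambda^+_y$ orthogonal to $w_3$. Unless $w_1$ and $w_2$ are both parallel to $w_3$, choose $u$ so that it is not orthogonal to both of them. Let $F$ be an oriented frame with $Fe_3=u$, and let $D=\diag(-1,-1,1)$. We use the two data $(y,F)$ and $(y,FD)$. For $\xi=(c_1\omega_1,c_2\omega_2,c_3\omega_3)$, we have
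\[
\langle\xi(y),F+FD\rangle=2c_3\langle w_3,u\rangle=0,
\]
so they form a zero.

Suppose that $\xi$ satisfies \eqref{eq:vert} for both data, so that $N=F^T\xi(y)$ and $DN$ are symmetric and trace-free. Then the third row and third column of $N$ vanish. This says that $c_3=0$ and that $c_a\langle w_a,u\rangle=0$ for $a=1,2$. By the choice of $u$, either $c_1c_2=0$ or $w_1$ is parallel to $w_2$. In both cases $N$ has rank at most $1$. A symmetric trace-free matrix of rank at most $1$ is zero, so $\xi=0$.
\end{proof}

\section{Existence results}

\subsection{Arbitrary metrics and a proof of Theorem \ref{thm:A}(a)}\label{sec:all}

By Theorem \ref{thm:B} and Lemma \ref{lem:perturb}(b), it suffices to find a regular zero with $\kappa(b)$ data that satisfies the hypothesis of that lemma. If $b=0$, any single datum will do, so assume $b>0$.

Apply Lemma \ref{lem:jets} to $W=V$, then to the kernel of the resulting map \eqref{eq:jetmap}, and so on, choosing a new point each time. After $n$ steps we have distinct points $y_j$, hyperplanes $P_j$ and a vector $\mathbf f$ with
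\[
\dim K(\mathbf f)\leq\max(b-4n,0).
\]
By Lemma \ref{lem:cluster}, we can place clusters at the $y_j$ so that all three spaces $K(\mathbf f_a)$ satisfy this bound.

Choose a coordinate function $c_j$ near $y_j$ with $\ker dc_j(y_j)=P_j$. Let $N'\subset\cC^{4n}$ be the submanifold on which the four points near $y_j$ stay in the level set of $c_j$ through $y_j$. By Lemma \ref{lem:cluster}, the annihilator of $D\Phi(TN')$ at our configuration is $\prod_aK(\mathbf f_a)$.

If $b\not\equiv1\bmod4$, take $n=\lceil b/4\rceil$, so that $4n=\kappa(b)$. Then the annihilator is zero. The clusters thus form a regular zero of $\Phi|_{N'}$, which is what Lemma \ref{lem:perturb}(b) requires.

If $b=4n+1$, then each $K(\mathbf f_a)$ lies in a line $\R\omega_a$ with $\omega_a\neq0$. By unique continuation, there is a point $y\notin\{y_j\}$ at which all three $\omega_a$ are non-zero. Lemmas \ref{lem:pair} and \ref{lem:perturb}(a) give a regular zero of the restriction of $\Phi$ to $N'\times\cC_y\times\cC_y$. It has $4n+2=\kappa(b)$ data. The functions $c_j$ and the positions of the last two data are held fixed on this submanifold, so Lemma \ref{lem:perturb}(b) applies again. \qed

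\subsection{Generic metrics and a proof of Theorem \ref{thm:C}}

Put $n=\lfloor b/7\rfloor+1$, so that $7n-1\geq b$, and fix distinct points $y_1,\dots,y_n$. The next proposition is proved by varying the conformal structure, in the manner of \cite[Section 4.3]{DK}.

\begin{proposition}\label{prop:generic}
Let one of the $P_j$ be a fixed hyperplane, and let the others be the full tangent spaces. The set of metrics for which $K(\mathbf f)=0$ for some $\mathbf f$ is open and dense in the $C^\infty$-topology.
\end{proposition}

\begin{proof}
Openness holds because $V$ and the spaces $\Lambda^+_{y_j}$ vary continuously with the metric.

For density, start with any metric, fix non-zero vectors $f^j$, and fix a ball $B$ whose closure misses the $y_j$. We vary the metric only in $B$. The functionals that define $K(\mathbf f)$ then span a fixed space $\mathcal L$ of self-dual currents supported at the $y_j$, and $\dim\mathcal L=7n-1\geq b$. It suffices to show that if the rank of $V\to\mathcal L^*$ is less than $b$, then an arbitrarily small variation increases it.

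In that case, there are a non-zero $\omega$ in the kernel and a non-zero $\ell\in\mathcal L$ that annihilates $V$. The latter condition allows us to solve $d^+\gamma=\ell$ for a current $\gamma$ that is smooth away from the $y_j$. Put $\eta=d^-\gamma$. Away from the $y_j$, this is a closed anti-self-dual form.

\medskip
\noindent\emph{Claim: The form $\eta$ is not identically zero on $X\setminus\{y_j\}$.}
\medskip

Assume the claim for now. By unique continuation, $\eta$ and $\omega$ are both non-zero at some point of $B$. So there is a section $\mu$ of $\mathrm{Hom}(\Lambda^+,\Lambda^-)$, supported in $B$, with $\int_X\langle\eta,\mu\omega\rangle\neq0$. Let $g_t$ be a family of metrics, equal to $g$ outside $B$, whose bundle of self-dual forms is the graph of $t\mu$. Extend $\omega$ to a smooth family of closed $g_t$-self-dual forms $\omega_t$. Its derivative $\dot\omega$ at $t=0$ is closed, and $\dot\omega^-=\mu\omega$. Therefore
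\[
0=\int_Xd\gamma\wedge\dot\omega=\ell(\dot\omega)-\int_X\langle\eta,\mu\omega\rangle ,
\]
and so $\ell(\dot\omega)\neq0$. The derivative of the map $V\to\mathcal L^*$ thus has a non-zero component from its kernel to its cokernel. Hence the rank is larger for small $t\neq0$.

We now prove the claim. If it fails, then $d\gamma=\ell+\eta$ is a closed current supported at the $y_j$. Work in coordinates near one of these points. By exactness of the Koszul complex, $d\gamma=d(\beta(\partial)\delta)$ there, where $\beta(\zeta)$ is a polynomial with values in covectors. Choose $\beta$ of least degree $m$, and let $\beta_m$ be its top homogeneous part.

Suppose $m\geq1$. Since $\ell=d^+(\beta(\partial)\delta)$ has order at most $1$, we have $(\zeta\wedge\beta_m(\zeta))^+=0$ for all real $\zeta$. A decomposable anti-self-dual form is zero, so $\zeta\wedge\beta_m=0$. Then $\beta_m=\phi\zeta$ for a polynomial $\phi$, and subtracting this term lowers the degree without changing $d(\beta(\partial)\delta)$. This contradicts the choice of $\beta$.

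So $\beta$ is constant, and the first order symbol of $\ell$ is $\zeta\mapsto(\zeta\wedge\beta)^+$. If $\beta\neq0$, this map is onto $\Lambda^+$. But the first order symbol of an element of $\mathcal L$ takes values in the line $\R f^j$. Hence $\beta=0$ at every $y_j$, and $\ell=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Apply Proposition \ref{prop:generic} once for each position $j$ of the hyperplane, and intersect the $n$ resulting open dense sets. Let $g$ lie in the intersection. By Lemma \ref{lem:cluster}, there is a single choice of frames for which all three factors vanish in all $n$ cases. The corresponding clusters form a regular zero with $4n$ data. For each $j$, the derivative $D\Phi$ remains surjective when one coordinate of the four points over $y_j$ is held fixed. Now apply Lemma \ref{lem:perturb}(b) and Theorem \ref{thm:B}.
\end{proof}

\section{Optimality}

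\subsection{Elliptic surfaces and a proof of Theorem \ref{thm:A}(b)}\label{sec:opt}

Write $b=4n-1$. Let $X$ be a simply-connected, relatively minimal elliptic surface with a section and with $\chi(\cO_X)=2n$, equipped with any K\"ahler metric. Then $p_g=2n-1$ and $b^+(X)=b$. The canonical bundle is $K=L^{\otimes2}$, where $L$ is the line bundle of $n-1$ fibers, and $L\cdot L=0$.

An instanton $A$ of charge $k$ defines a holomorphic rank two bundle $E$ with trivial determinant. By Riemann--Roch,
\[
\chi(E\otimes L)=2\chi(\cO_X)-k=b+1-k .
\]
Since $E\cong E^*$, Serre duality gives $h^2(E\otimes L)=h^0(E\otimes L)$. So if $k\leq b$, then $E\otimes L$ has a non-zero holomorphic section $\sigma$.

The square $\sigma\otimes\sigma$ is a non-zero holomorphic section of $\mathrm{Sym}^2E\otimes K\cong\mathrm{End}_0E\otimes K$. That is, it is a $d_A$-closed $(2,0)$-form with values in the complexified adjoint bundle. Its real part is a non-zero $d_A$-closed self-dual form, and so it is orthogonal to the image of $d_A^+$. Hence $A$ is not regular. \qed

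\subsection{Remaining issues}\label{sec:issues}

We close with three questions that our results leave open.

\begin{itemize}
\item[(a)] \emph{Other values of $b^+$.} Theorem \ref{thm:A} gives the exact threshold when $b\equiv3\bmod4$, and so the slope $1$ cannot be lowered. We have not proved that $\kappa(b)$ is optimal in the other residue classes. In particular, we do not know whether $b+2$ can be replaced by $b+1$ when $b\equiv2\bmod4$.

\smallskip
\item[(b)] \emph{Obstructed instantons.} Theorem \ref{thm:A}(b) excludes only regular instantons. If obstructed ones are allowed, then Theorem \ref{thm:A}(a) is an upper bound for the threshold, and we do not know whether its slope is optimal.

\smallskip
\item[(c)] \emph{Generic metrics.} When $b_1(X)=0$, Theorem \ref{thm:C} and the index formula place the least charge for a generic metric between $\frac38(b+1)$ and $4\lfloor b/7\rfloor+4$. A cluster has $32$ parameters, and in Lemma \ref{lem:cluster} they account for at most $21$ conditions. To close the gap by gluing, one would need zeros of $\Phi$ at which almost all of the parameters act independently.
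\end{itemize}

\end{document}
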